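\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tsig}{\tilde\sigma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
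\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Lifting pluricanonical forms up to Frobenius]{Lifting pluricanonical forms up to Frobenius without the relative MMP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brivio deduced from the MMP and Abundance Conjectures over a DVR of residue characteristic $p$ that pluricanonical forms on the special fiber of a family of klt pairs lift after raising them to a power of $p$. We replace both conjectures by the existence of a good minimal model of the generic fiber. The result covers all log smooth families of lc pairs, and singular lc families satisfying Brivio's condition on non-canonical centers whose special fiber has a log resolution. Together with the recent good minimal model theorem in characteristic zero, this proves invariance of the log Kodaira dimension for such families in mixed characteristic, in every dimension and for every $p$. We also show that the ratio of the plurigenera of the two fibers tends to a power of $p$, and to $1$ if the ramification index is at most $p-2$. This bound is sharp.
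\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Plurigenera are constant in smooth projective families of complex varieties by Siu's theorem \cite{Siu}, and the same is true for log smooth families of lc pairs \cite[Theorem 4.2]{HMX18}. Over a DVR of residue characteristic $p$, even the sufficiently divisible plurigenera can jump \cite{Bri20,Kol,Bri}. Brivio \cite[Theorem 1.1]{Bri}, following Nakayama \cite{Nak}, identified the statement that should survive: for suitable families of klt pairs, a $p^e$-th power of every pluricanonical form lifts. His proof assumes the MMP and Abundance Conjectures for the total space over the DVR.

We prove this lifting statement without running any MMP in positive or mixed characteristic. Throughout, $V$ is an excellent DVR with perfect residue field of characteristic $p>0$, and $S=\Spec V$ has closed point $s$ and generic point $\eta$.

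\begin{theorem}\label{t-main}
Let $(X,\Delta)\to S$ be a projective family of pairs with lc geometric fibers. Assume one of the following.
\begin{itemize}
\item[(a)] $(X,\Delta)$ is log smooth over $S$.
\item[(b)] $(X_s,\Delta_s)$ has a projective log resolution, and every non-canonical center of $(X,\Delta+X_s)$ contained in $\bB_-(K_X+\Delta)$ is horizontal.
\end{itemize}
If $K_{X_\eta}+\Delta_\eta$ is pseudoeffective, assume that the geometric generic fiber has a good minimal model. Then for every $m\geq1$ such that $m(K_X+\Delta)$ is Cartier there is $e\geq0$ with
\[
H^0(X_s,m(K_{X_s}+\Delta_s))^{p^e}\subset H^0(X,mp^e(K_X+\Delta))|_{X_s}.
\]
In particular $\kappa(X_s,K_{X_s}+\Delta_s)=\kappa(X_\eta,K_{X_\eta}+\Delta_\eta)$. If the log canonical ring of $(X_s,\Delta_s)$ is finitely generated, then one $e$ works for all $m$, and the log canonical ring of $(X,\Delta)$ is finitely generated over $V$.
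\end{theorem}

Every projective lc pair of characteristic zero with pseudoeffective log canonical divisor has a good minimal model, by the recent preprints \cite[Theorem 11.1]{OAI} and \cite[Theorem 1.1]{HJL}. For klt pairs of general type this is in \cite{BCHM}. Hence:

\begin{corollary}\label{c-mixed}
If $V$ has mixed characteristic, Theorem \ref{t-main} holds without the assumption on good minimal models. In particular, the log Kodaira dimension is constant in log smooth projective families of lc pairs over $V$.
\end{corollary}

In mixed characteristic, almost all forms lift with an exponent that depends only on $V$. Write $P_m(X_t)=h^0(X_t,m(K_{X_t}+\Delta_t))$, and let $v$ be the normalized valuation of $V$.

\begin{theorem}\label{t-effective}
In Theorem \ref{t-main}, suppose that $\kappa\geq0$, and let $m$ tend to infinity through the multiples of a sufficiently divisible integer.
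\begin{enumerate}
\item The ratio $P_m(X_s)/P_m(X_\eta)$ converges to a power of $p$.
\item There is $e_0$ such that the forms of degree $m$ whose $p^{e_0}$-th power lifts make up a subspace of dimension $(1-o(1))P_m(X_s)$.
\item In mixed characteristic, \textup{(2)} holds for every $e_0\geq0$ with
\[
p^{e_0}>\frac{p}{(p-1)^2}\,v(p).
\]
In particular $P_m(X_s)/P_m(X_\eta)\to1$ if $v(p)\leq p-2$.
\end{enumerate}
\end{theorem}

The bound $p-2$ is sharp. So is the bound on $e_0$ over $W(\overline{\mathbf F}_p)[\zeta_{p^j}]$, for all odd $p$ and all $j\geq1$; see Section \ref{s-example}.

Earlier unconditional results concern families of surfaces \cite{KU,EH,BBS} and good minimal models satisfying a cohomological vanishing \cite[Theorem 1.2]{Bri}. Certain families of threefolds of general type are treated in \cite[Corollary 1.3]{Bri}, assuming resolution in dimension four. Abundance for threefolds \cite{BWX} now gives the following, in both positive and mixed characteristic.

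\begin{corollary}\label{c-threefolds}
Let $p>42$, and let $(X,\Delta)\to S$ be a projective family of threefold pairs with lc geometric fibers. Assume \textup{(a)}, or the condition on non-canonical centers in \textup{(b)}. Then the conclusions of Theorem \ref{t-main} hold with $e$ independent of $m$.
\end{corollary}

These results come from a criterion that applies to any divisor. Good models of divisors are defined in Section \ref{s-prelim}.

\begin{theorem}\label{t-criterion}
Let $X\to S$ be a projective family, let $L$ be a Cartier divisor, and let $A$ be an ample divisor. Suppose that $L_{\bar\eta}$ has a good model and that
\begin{equation}\label{e-vol}
\vol(L_s+tA_s)=\vol(L_\eta+tA_\eta)\qquad\text{for all }0<t\ll1.
\end{equation}
Then for each $\sigma\in H^0(X_s,mL_s)$, some $\sigma^{p^e}$ lifts to $X$. If $L_\eta$ is big, \eqref{e-vol} can be replaced by $\vol(L_s)=\vol(L_\eta)$, and this equality is also necessary.
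\end{theorem}

If $L$ is semiample on both fibers, this follows from the relative semiampleness theorems of Cascini--Tanaka \cite{CT} and Witaszek \cite{Wit}. Here $L$ need not be nef, and the section ring of $L_s$ need not be finitely generated.

Three things separate Theorem \ref{t-main} from a fully unconditional form of \cite[Theorem 1.1]{Bri}. In equicharacteristic $p$ we still need a good minimal model of the generic fiber. In case (b) we need a resolution of the special fiber. And without finite generation on $X_s$, we obtain an exponent independent of $m$ only in the asymptotic sense of Theorem \ref{t-effective}. Brivio's hypotheses imply both the good minimal model and the finite generation.

Section \ref{s-prelim} collects notation and quoted results. Section \ref{s-envelopes} proves an auxiliary continuity theorem for non-Archimedean envelopes. The main argument is in Section \ref{s-criterion}. Section \ref{s-volumes} checks \eqref{e-vol} for log canonical divisors. The results above are deduced in Section \ref{s-proofs}, and Section \ref{s-example} discusses sharpness.

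\subsection{Outline of the proof}
Instead of a lift of $\sigma$, we look for a polynomial $P(z)$ whose coefficients are sections on $X_\eta$ and most of whose roots reduce to $\sigma$. A dimension count based on \eqref{e-vol} produces one, but its coefficients carry a small ample twist and it is not monic. We remove the twist by taking a norm down to the section ring $R$ of $L_\eta$. The leading coefficient of $P$ is its value at the vertex of the cone $\Proj R[z]$, and continuity of an envelope at that singular point makes $P$ monic. The differences of the roots then show that, at every point of a suitable model, a majority of the roots are congruent. These majorities glue to a section of a nef line bundle on the reduced special fiber, and a $p^e$-th power of it lifts by Fujita vanishing. Applying Ax's lemma to $P$ gives the effective bound.

\section{Preliminaries}\label{s-prelim}

\subsection{Notation and conventions}
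Let $K$, $\Bbbk$ and $\varpi$ be the fraction field, the residue field and a uniformizer of $V$. A \emph{projective family} is a flat projective morphism $X\to S$ whose geometric fibers are normal and integral, of dimension $d\geq1$. In a \emph{family of pairs}, $\Delta$ is an effective $\bQ$-divisor without vertical components and $K_X+\Delta$ is $\bQ$-Cartier. It is \emph{log smooth} if $X$ is smooth over $S$ and $\Delta$ has relative simple normal crossing support. A \emph{non-canonical center} is the center of a divisor of negative discrepancy. The set $\bB_-(D)$ is the union of the stable base loci of $D+A$ over all ample $\bQ$-divisors $A$.

A \emph{good model} of a Cartier divisor $L$ on a normal projective variety $Y$ consists of birational morphisms $f_1\colon Y'\to Y$ and $f_2\colon Y'\to Y^{\rm m}$ of normal projective varieties and a semiample $\bQ$-Cartier divisor $L^{\rm m}$ on $Y^{\rm m}$, such that $f_1^*L-f_2^*L^{\rm m}$ is effective and $f_2$-exceptional. A good minimal model of a pair gives a good model of each Cartier multiple of its log canonical divisor.

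We use condition (b) only through the following form of easy adjunction.

\begin{lemma}\label{l-adj}
In case \textup{(b)}, if $E$ is a divisor over $X_s$ with $a(E,X_s,\Delta_s)<0$, then its center is not contained in $\bB_-(K_X+\Delta)$.
\end{lemma}
\begin{proof}
Choose a normal birational model of $X$ such that the center of $E$ on the strict transform of $X_s$ is a divisor. Localize at its generic point, and take a log resolution of the resulting excellent surface. Now $E$ is a closed point of the strict transform of $X_s$. By adjunction, the other component of the crepant boundary through this point has coefficient $-a(E,X_s,\Delta_s)$. Blowing up the point gives a divisor of negative discrepancy for $(X,\Delta+X_s)$ with the same center as $E$. This center is vertical.
\end{proof}

The conclusion of Lemma \ref{l-adj} is preserved by extensions of $V$ with algebraic residue extension. Volumes and the images of restriction maps are compatible with such extensions. So from now on \emph{$V$ is complete, $\Bbbk$ is algebraically closed, and the good models we use are defined over $K$.}

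\subsection{Divisorial valuations}
Let $F/K$ be finitely generated. A real valuation of $F$ extending $v$ is \emph{divisorial} if its residue field has transcendence degree $\operatorname{trdeg}_KF$ over $\Bbbk$. It is then discrete, and its ring is essentially of finite type over $V$. Being divisorial is preserved by restriction to subfields containing $K$, by finite extensions and by Gauss extensions.

\begin{lemma}[Cauchy estimate]\label{l-cauchy}
Let $\partial^\alpha$ be the Hasse derivatives of $F/K$ with respect to a separating transcendence basis $x$. Let $w$ be a discrete valuation of $F$, possibly trivial on $K$, whose ring $\cO_w$ is essentially of finite type over $V$. There is $C$ such that $w(\partial^\alpha f)\geq w(f)-C|\alpha|$ for all $f\in F$ and all $\alpha$.
\end{lemma}
\begin{proof}
The map $f\mapsto\sum\partial^\alpha f\,T^\alpha$ is a ring homomorphism. Each of these series has positive radius of convergence for $w$, by the implicit function theorem applied to the minimal polynomial of $f$ over $K(x)$. Write $\cO_w$ as a localization of $V[b_1,\dots,b_r]$, with $b_1$ a uniformizer. After rescaling $T$, each $b_i$ maps into $b_i(1+(T)\cO_w[[T]])$. Then $\cO_w$ maps into $\cO_w[[T]]$, so every unit $f$ maps into $f(1+(T)\cO_w[[T]])$. The same follows for all $f\neq0$.
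\end{proof}

\begin{lemma}[Izumi estimate]\label{l-izumi}
Let $E/K$ be finitely generated, and let $B=\bigoplus_{j\geq0}B_j$ be a finitely generated normal graded domain with $B_0=E$. Let $w$ be a divisorial valuation of $\Frac B$, and let $T\subset E$ be the ring of $w|_E$, with uniformizer $\pi$.
\begin{enumerate}
\item Let $\mathcal B\subset B$ be a finitely generated graded $T$-algebra with $\mathcal B_0=T$ and $\mathcal B\otimes E=B$. There is $C$ such that $\pi^{Cj}f\in\mathcal B$ whenever $f\in B_j$ and $w(f)\geq0$.
\item If $w'$ is divisorial and $w'|_E=w|_E$, there is $C$ such that $|w(f)-w'(f)|\leq Cj$ for $0\neq f\in B_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) does not depend on $\mathcal B$. So assume that $\mathcal B$ is normal and that $w$ is centered at $\mathfrak m=(\pi,\mathcal B_{>0})$. The ring $\mathcal B_{\mathfrak m}$ is excellent and normal, hence analytically irreducible. The Izumi--Rees theorem \cite{Rees,HS} then gives $w\leq C\operatorname{ord}_{\mathfrak m}$. An element of $\mathcal B_j\setminus\pi\mathcal B_j$ has order at most $j$, which proves (1). Since $w$ and $w'$ are at least $-Cj$ on $\mathcal B_j$ for large $C$, (2) follows by applying (1) to both.
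\end{proof}

\subsection{Approximation and vanishing}
We use the following forms of Fujita approximation, valid in any characteristic \cite{KK,LM,Tak}.
\begin{itemize}
\item[(F1)] Let $\Lambda\subset\bN\times\bZ^n$ be a semigroup whose slices satisfy $\Lambda_m\subset[-Cm,Cm]^n$, and let $\delta>0$. Some finitely generated subsemigroup $\Lambda'$ has $\#(\Lambda_m\setminus\Lambda'_m)\leq\delta m^n$ for $m\gg0$.
\item[(F2)] Let $R$ be a graded subalgebra of a section ring of a projective $\Bbbk$-variety, with $R_1\neq0$ and transcendence degree $\kappa+1$. Then $\dim R_m/m^\kappa$ has a finite positive limit. It is the supremum of the corresponding limits for finitely generated graded subalgebras containing $R_1$.
\item[(F3)] If $D$ is big on a projective variety of dimension $d$ and $M_m$ is the free part of a resolution of $|mD|$, then $(M_m^d)/m^d\to\vol(D)$.
\end{itemize}

\begin{theorem}[{\cite{Bha}, \cite[Theorem C]{BMP}}]\label{t-plus}
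Let $Y$ be integral and projective, let $M$ be big and semiample, and let $Y^+$ be the absolute integral closure. If $Y$ is a $\Bbbk$-variety of dimension $d$, then $H^i(Y^+,-M)=0$ for $i<d$. If $Y$ is flat of relative dimension $d$ over $V$, then $H^d(Y^+,-M)$ has no $\varpi$-torsion.
\end{theorem}

The second assertion is the consequence of $H^d(R\Gamma_{(\varpi)}R\Gamma(Y^+,-M))=0$ that we need.

\section{Envelopes}\label{s-envelopes}

Let $Y$ be a normal integral projective $K$-scheme of dimension $n$, and let $Y^\an$ be its Berkovich space for $|\cdot|=\exp(-v)$. Let $L$ be an ample line bundle with a model metric. Fix a finite nonempty set $\cD\subset Y^\an$ of divisorial points, and real numbers $c_x$ for $x\in\cD$. Put
\begin{gather*}
\cR_k=\{f\in H^0(Y,kL):\log\|f(x)\|\leq kc_x\text{ for all }x\in\cD\},\\
\psi=\sup\{\tfrac1k\log\|f\|: k\geq1,\ f\in\cR_k\}.
\end{gather*}

\begin{theorem}\label{t-envelope}
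The function $\psi$ is continuous on $Y^\an$.
\end{theorem}

In residue characteristic zero this is due to Boucksom--Favre--Jonsson \cite{BFJ} for smooth $Y$ and to Wu \cite{Wu} in general. Trivially valued fields are treated in \cite{FHX}. For discretely valued fields of residue characteristic $p$, the papers \cite{GJKM,FGK} treat smooth $Y$ assuming resolution of singularities. We need singular $Y$ without that assumption, so we give a proof. The passage from smooth to singular $Y$ is suggested by the use of the local maximum principle by Forn\ae ss and Narasimhan \cite{FN}.

The function $\psi$ is lower semicontinuous, and it is bounded by Lemma \ref{l-izumi}(1). We may replace $L$ by a multiple. We may also change the metric, adjusting the $c_x$ so that $\cR=\bigoplus\cR_k$ is unchanged. If $Y'\to Y$ is finite and surjective with $Y'$ normal and integral, and we pull back all the data, then the new envelope is the pullback of $\psi$. Indeed, the characteristic polynomial of a section in the new $\cR_k$ has coefficients in $\cR$. As $Y^\an$ is a topological quotient of $Y'^{\an}$, we may replace $Y$ by $Y'$.

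\begin{lemma}\label{l-smooth}
Theorem \ref{t-envelope} holds if $Y$ is smooth over $K$ and has a $K$-point $y_1$.
\end{lemma}
\begin{proof}
Fix $y\in Y^\an$. After replacing $L$ by a multiple, choose $t_0,\dots,t_n\in\cR_1$ such that $U=\{t_0\neq0\}$ contains $y$ and $y_1$, and the $x_i=t_i/t_0$ are \'etale coordinates on $U$. For $f\in H^0(Y,kL)$ put
\[
f_\alpha=t_0^k\,\partial^\alpha(f/t_0^k).
\]
Apply Lemma \ref{l-cauchy} to the points of $\cD$ and to the components of $\dv t_0$. We get $C$ with $(\varpi t_0)^{C|\alpha|}f_\alpha\in\cR_{k+C|\alpha|}$ for all $f\in\cR_k$. Let $N\subset U^\an$ be a compact neighborhood of $y$ containing $y_1$. Since $\psi$ is bounded, there is $C_1\geq1$ with
\begin{equation}\label{e-cauchy}
\|f_\alpha(y')\|\leq C_1^{|\alpha|}\exp(k\psi(y'))\qquad(f\in\cR_k,\ y'\in N).
\end{equation}
Put $\|f\|'_{y'}=\max_\alpha\|f_\alpha(y')\|(2C_1)^{-|\alpha|}$. This is multiplicative and ultrametric in $f$. By \eqref{e-cauchy} it is continuous in $y'\in N$, and for $f\in\cR_k$ it lies between $\|f(y')\|$ and $\exp(k\psi(y'))$. If $g\in V[t_0,\dots,t_n]$ is a form of degree $j$ with a unit coefficient, Taylor's formula for polynomials gives
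\begin{equation}\label{e-primitive}
\log\|g\|'_{y'}\geq-C_2j\qquad(y'\in N),
\end{equation}
with $C_2$ independent of $g$.

\emph{Claim. For each $\delta>0$ there is a finitely generated graded $V$-subalgebra $\cR'\subset\cR$ such that $\cR_m/\cR'_m$ has length at most $\delta m^{n+1}$ for $m\gg0$.}

Fix a finitely generated $\cR^0\subset\cR$ with $\cR^0\otimes K=\cR\otimes K$. Lemma \ref{l-izumi} gives $C_3$ with $\varpi^{C_3m}\cR_m\subset\cR^0$. For $0\neq f\in\cR_m$, let $\nu(f)\in\bN^n$ be the least exponent, in the degree-lexicographic order, in the expansion of $f/t_0^m$ at $y_1$. Let $b(f)\in\bZ$ be the $\varpi$-adic order of its coefficient. Then $|\nu(f)|\leq Cm$, and $b(f)\geq-Cm$ by \eqref{e-cauchy}, for a suitable $C$.

By (F1), finitely many elements of $\cR$ generate a subsemigroup $\Lambda'$ of $\Lambda=\{(m,\nu(f))\}$ that misses at most $\delta m^n$ points in each large degree $m$. Choose $T$ such that these elements satisfy $b(f)\leq T\deg f$. By (F1) again, finitely many further elements generate all but $\delta m^{n+1}$ of the points of degree $m$ in $\{(m,\nu(f),b(f)):b(f)\leq Tm\}$. Let $\cR'$ be generated by all these elements and $\cR^0$. The length of $\cR_m/\cR'_m$ is the number of pairs $(\nu,b)$ attained on $\cR_m$ but not on $\cR'_m$. If $\nu\in\Lambda'_m$, such a pair has $b\leq Tm$. Every other $\nu$ occurs in at most $C_3m$ such pairs. So the length is at most $(1+C_3)\delta m^{n+1}$, and the claim follows.

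Given $\eps\in(0,1)$, take $\delta$ small compared with $\eps^{n+1}$. Let $f\in\cR_m$ with $m\gg0$, and put $j=\lceil\eps m\rceil$. Multiplication by $f$ maps the free module $V[t]_j$ of rank $\binom{j+n}n$ to $\cR_{m+j}/\cR'_{m+j}$, whose length is less than $j\binom{j+n}n$. By the theory of elementary divisors, $\varpi^jgf\in\cR'$ for some form $g$ of degree $j$ with a unit coefficient. For $y'$ in some neighborhood of $y$, each of the finitely many generators $h$ of $\cR'$ satisfies $\log\|h\|'_{y'}\leq(\psi(y)+\eps)\deg h$. For such $y'$, \eqref{e-primitive} gives
\[
\log\|f(y')\|\leq(m+j)(\psi(y)+\eps)+(C_2-\log|\varpi|)j.
\]
Applying this to high powers of sections, we get $\psi(y')\leq\psi(y)+O(\eps)$. So $\psi$ is upper semicontinuous at $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-envelope}]
By \cite{dJ}, after replacing $Y$ by a finite cover and $K$ by a finite extension, there is a projective birational morphism $g\colon W\to Y$ with $W$ smooth over $K$ and $W(K)\neq\emptyset$. Let $A$ be very ample on $W$, with a Fubini--Study metric. Replacing $L$ by a multiple, we may assume that there is a section $0\neq c\in H^0(W,g^*L-A)$. We may also assume that $L$ and its metric are pulled back from $\cO(1)$ by a finite generically \'etale map $(t_0:\dots:t_n)\colon Y\to\bP^n$. Scale $c$ so that $\log\|c(x)\|\leq c_x$ on $\cD$.

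\emph{Step 1: an upper semicontinuous majorant.}
For rational $\eps>0$, call $f\in H^0(W,kg^*L+\eps kA)$ \emph{admissible} if $\log\|f(x)\|\leq kc_x$ on $\cD$. Let $\varphi_\eps$ be the supremum of $\frac1k\log\|f\|$ over admissible $f$. It is continuous by Lemma \ref{l-smooth}. Multiplying by sections of $A$ shows that, as $\eps\to0$, it decreases to an upper semicontinuous function $\varphi\geq g^*\psi$. If $f$ is admissible then $fc^{\eps k}\in\cR_{(1+\eps)k}$. Hence $\varphi=g^*\psi$ wherever $c\neq0$, and in particular at divisorial points.

We show that $\varphi$ is constant on the fibers of $g^\an$. The fibers of $g$ are geometrically connected. So it suffices to show that $\varphi$ is constant on $\Gamma^\an$, where $\Gamma$ is a smooth connected projective curve over a complete algebraically closed extension of $K$, with a map to $W$ that is contracted by $g$. On $\Gamma$, an admissible $f$ is a section of $\eps kA$. By the slope formula \cite{BPR}, if $f|_\Gamma\neq0$, the values of $\log\|f\|$ at two fixed points of type 2 differ by $O(\eps k)$. So $\varphi$ takes one value $a$ at all points of type 2. These points are dense and $\varphi_\eps$ is continuous, so $\varphi_\eps\geq a$ on $\Gamma^\an$. By the maximum principle, $\varphi_\eps$ attains its maximum on a finite set of points of type 2 that is independent of $\eps$. Hence $\varphi\equiv a$.

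Thus $\varphi=g^*\psi^\sharp$ for a bounded upper semicontinuous function $\psi^\sharp\geq\psi$. It remains to show that $\psi^\sharp=\psi$. Suppose not.

\emph{Step 2: choice of a bad point.}
Let $\tilde Y\to\bP^n$ be the normalized Galois closure of $Y\to\bP^n$, with group $G$. We pull back $L$, $\cD$, $\psi$ and $\psi^\sharp$ to $\tilde Y$, and define $\cR$ there. Among the points with $\psi^\sharp>\psi$, choose $y_0$ with minimal inertia group $H$. Let $Z\subset\tilde Y$ be the fixed locus of $H$. We may assume $t_0(y_0)\neq0$. Taking a norm under $H$, we find an $H$-invariant $J\in\cR_b$ with $J(y_0)\neq0$ that vanishes on $\{t_0=0\}$ and on the fixed locus of each $\gamma\in G\setminus H$. Then the $x_i=t_i/t_0$ are \'etale coordinates on $\{J\neq0\}/H$. Put
\[
u=(1-\theta)\psi^\sharp+\frac\theta b\log\|J\|,\qquad \bar u=\frac1{|H|}\sum_{\gamma\in H}\gamma^*u,
\]
where $\theta\in(0,1)$ is rational and so small that $u(y_0)>\psi(y_0)$. Outside $Z\cup\{J=0\}$ the inertia groups are proper subgroups of $H$. So $u\leq\psi$ outside $Z$, and also on $\cD$. The upper semicontinuous function $u-\psi$ therefore attains its maximum $\mu>0$ at a point $y\in Z^\an$ with $J(y)\neq0$.

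\emph{Step 3: a section that is large at $y$.}
Let $\mathcal E$ be a finite set of divisorial points, and let $\delta>0$. We construct a section $h$ of a multiple of $L$ with
\begin{equation}\label{e-h}
\frac{\log\|h(y)\|}{\deg h}\geq u(y)-\delta,\qquad\frac{\log\|h\|}{\deg h}\leq\bar u+\delta\ \text{ on }\mathcal E.
\end{equation}
Choose a pointed smooth curve $(\Gamma,o)$ over a complete algebraically closed extension of $K$, and a map $\beta\colon\Gamma\to\tilde Y$ sending $o$ to $y$. We choose it so that every $\gamma\circ\beta$ lies generically over the locus where $g$ is an isomorphism and $c\neq0$. For $\gamma\in H$, the map $\gamma\circ\beta$ induces a map $\Gamma\to W$. It sends $o$ to a point $w_\gamma$, and $\varphi(w_\gamma)=\psi^\sharp(y)$ by Step 1.

For each $\eps$ there is an admissible $f$, of degree $k$ as divisible as we like, with $\log\|f(w_\gamma)\|\geq k(\psi^\sharp(y)-\eps)$ for all $\gamma\in H$. To find it, choose one section for each $\gamma$ and take a general $V$-linear combination. Put $k_0=|H|k/(1-\theta)$ and
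\[
\Phi=J^{\theta k_0/b}\prod_{\gamma\in H}\gamma^*(fc^{\eps k}).
\]
Below, implied constants do not depend on $\eps$, $k$ or $f$. The section $\Phi$ is $H$-invariant, has degree $k_0+O(\eps k)$, and satisfies $\log\|\Phi\|\leq k_0\bar u+O(\eps k)$. Only the factors $c$ vanish at $o$. So $\beta^*\Phi$ vanishes at $o$ to order $\nu=O(\eps k)$, and its leading coefficient has logarithmic norm at least $k_0u(y)-O(\eps k)$. By Taylor's formula on $\{J\neq0\}/H$, this coefficient is a linear combination of the values $\Phi_\alpha(y)$ with $|\alpha|\leq\nu$, where $\Phi_\alpha$ is defined as in Lemma \ref{l-smooth}. The scalars in this combination have absolute value at most $\exp(O(\nu))$, because the series $x_i\circ\beta$ converge. Hence
\[
\log\|\Phi_\alpha(y)\|\geq k_0u(y)-O(\eps k)\quad\text{for some }|\alpha|\leq\nu.
\]
By Lemma \ref{l-cauchy} for the components of $\dv J$, the section $h=J^{C|\alpha|}\Phi_\alpha$ is regular for a fixed $C$. By the same lemma for the points of $\mathcal E$, we have $\log\|h\|\leq k_0\bar u+O(\eps k)$ on $\mathcal E$. So \eqref{e-h} holds for small $\eps$.

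\emph{Step 4: gluing.}
Let $\lambda=\max\|s_i\|$, where the $s_i$ are sections of one multiple of $L$ with common zero locus $Z$. (If $H=1$, then $\lambda=0$.) For $\gamma\in H$, the function $\gamma^*u-\psi$ is upper semicontinuous and at most $\mu$ on $Z$. So there is $r\in|K^\times|$ such that all these functions are less than $\mu(1+\frac1{2|H|})$ on $\{\lambda\leq r\}$. On the compact set
\[
Q=\{|\varpi|r\leq\lambda\leq r\}\cup(\cD\cap\{\lambda\leq r\})
\]
we also have $u\leq\psi$. Averaging over $H$ gives $\bar u<\psi+\mu'$ on $Q$, with $\mu'=\mu(1-\frac1{2|H|})$. By compactness, $\bar u<\phi+\mu'$ on $Q$ for some $\phi=\frac1a\log\max\|f_i\|$, where the $f_i\in\cR_a$ have no common zero.

By the maximum principle there is a finite set $\mathcal E\subset Q$ of divisorial points such that, for every section $h$, the supremum over $Q$ of $(\log\|h\|)/\deg h-\phi$ equals its supremum over $\mathcal E$. Choose a rational $\mu''\in(\mu',\mu)$, and apply Step 3 with $\delta$ small. Then $\chi=(\log\|h\|)/\deg h-\mu''$ satisfies
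\[
\chi\leq\phi\ \text{ on }Q,\qquad\chi(y)>\psi(y).
\]
After taking powers and rescaling $h$, we may write $\chi=\frac1a\log\|h\|$. Define $\phi'=\phi$ on $\{\lambda\geq|\varpi|r\}$ and $\phi'=\max(\phi,\chi)$ on $\{\lambda\leq r\}$.

Take a normal model $\cY$ of $\tilde Y$ on which a multiple of $L$ has an ample extension, and on which $(f_i)$ and $(f_i,h)$ generate line bundles $\cM_1$ and $\cM_2$. After further blowing up, the conditions $\lambda\geq|\varpi|r$ and $\lambda\leq r$ define open subsets $U_1$ and $U_2$ of $\cY_s$, and their strict versions define closed subsets. The bundles agree along $U_1\cap U_2$. So they glue to a line bundle $\cM$, equal to $\cM_i$ along $U_i$, which defines $\phi'$. The two closed subsets cover $\cY_s$, so each integral curve in $\cY_s$ lies in $U_1$ or in $U_2$. Hence $\cM$ is nef.

Perturbing $\cM$ by the ample extension shows that $\phi'$ is a uniform limit of functions $\frac1k\log\max\|h_i\|$ with $h_i\in H^0(\tilde Y,kL)$. Since $\phi'(x)=\phi(x)\leq c_x$ on $\cD$, it follows that $\phi'\leq\psi$. But $\phi'(y)\geq\chi(y)>\psi(y)$, a contradiction.
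\end{proof}

\section{Polynomials and lifting}\label{s-criterion}

Let $X$, $L$ and $A$ be as in Theorem \ref{t-criterion}, with either form of the hypothesis on volumes, and let $\sigma\in H^0(X_s,L_s)$. Let $F$ be the function field of $X$. We also write $v$ for the valuation of $F$ given by $X_s$. We choose $L$ and $A$ without vertical components, and we regard sections as elements of $F$. Put
\[
R=\bigoplus_{i\geq0}H^0(X_\eta,iL),\qquad\text{so that}\qquad H^0(X,iL)=\{f\in R_i:v(f)\geq0\}.
\]
The ring $R$ is normal and finitely generated. We extend valuations to graded rings by taking the minimum over homogeneous components. Let $z$ be a variable of degree one. Fix $\tsig\in F$ with $v(\tsig)\geq0$ reducing to $\sigma$. For $\rho\in\bZ$, define a divisorial valuation of $F(z)$ by
\[
v_\rho\Big(\sum a_i(z-\tsig)^i\Big)=\min_i\,(v(a_i)+i\rho).
\]

\begin{proposition}\label{p-monic}
For every $\delta>0$ there is a homogeneous $P\in R[z]$ of some degree $k\geq1$, with $z^k$-coefficient equal to $1$, such that $v_1(P)>(1-\delta)k$.
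\end{proposition}
\begin{proof}
\emph{Step 1: counting.}
Fix $\theta\in(0,1)$. Let $\eps>0$ be any rational number so small that \eqref{e-vol} holds for $0<t\leq\eps/\theta$. For $k$ divisible put $j=\eps k$, and consider the $K$-vector space of polynomials
\[
P=\sum_{i=0}^kc_iz^{k-i},\qquad c_i\in H^0(X_\eta,iL+jA).
\]
Let $\mathcal P$ be the lattice $\{v_1(P)\geq k\}$ in it. Write $P\in\mathcal P\setminus\varpi\mathcal P$ as $\sum\varpi^ia_i(z-\tsig)^{k-i}$. Then $\min v(a_i)=0$. Let $i(P)$ be the least index with $v(a_i)=0$.

Changing the lift $\tsig$ translates $(z-\tsig)/\varpi$ by a $v$-integral element. So it changes neither $i(P)$ nor the reduction $\bar a_{i(P)}$. If $\tsig$ is a regular lift of $\sigma$ on an open subset of $X$, then each $a_i$ is a section of $iL+jA$ on that subset, by normality. Thus $\bar a_{i(P)}\in H^0(X_s,i(P)L+jA)$. This gives a filtration of $\mathcal P/\varpi\mathcal P$ whose $i$-th graded piece embeds in $H^0(X_s,iL+jA)$. If $i(P)>\theta k$ for all $P$, then
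\[
\sum_{0\leq i\leq k}h^0(X_\eta,iL+jA)\leq\sum_{\theta k<i\leq k}h^0(X_s,iL+jA).
\]
If this held for all large divisible $k$, dividing by $k^{d+1}/d!$ would give
\[
\int_0^1\vol(tL_\eta+\eps A_\eta)\,dt\leq\int_\theta^1\vol(tL_s+\eps A_s)\,dt=\int_\theta^1\vol(tL_\eta+\eps A_\eta)\,dt.
\]
This is false, since $tL_\eta+\eps A_\eta$ is big for small $t>0$. So some $P$ has $i(P)\leq\theta k$, and therefore
\begin{equation}\label{e-P}
v_1(P)=k,\qquad v_{-\rho}(P)\leq-\rho k+(1+\rho)\theta k\quad\text{for all }\rho\geq0.
\end{equation}
If $L_\eta$ is big and $\vol(L_s)=\vol(L_\eta)$, the same argument works with $\eps=0$.

\emph{Step 2: removing the twist.}
We claim that, for each $\rho\geq1$,
\begin{equation}\label{e-sup}
\sup_{P'}\frac{v_1(P')-v_{-\rho}(P')}{\deg P'}\geq1+\rho,
\end{equation}
where $P'$ runs over the nonzero homogeneous elements of $R[z]$ of positive degree. If $\eps=0$ is allowed, this follows from \eqref{e-P} as $\theta\to0$.

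In general, let $(Y^{\rm m},L^{\rm m})$ be the good model, and choose a very ample divisor $B\geq f_{2*}f_1^*A_\eta$. The bigraded ring $\cS=\bigoplus_{i,j\geq0}H^0(Y^{\rm m},iL^{\rm m}+jB)$ is normal. Its part with $j=0$ is $R$, it is finite over $R[\cS_{0,1}]$, and $\cS_{i,j}\supset H^0(X_\eta,iL+jA)$. By Noether normalization there are $t_0,\dots,t_r\in\cS_{0,1}$, algebraically independent over $R$, and a homogeneous $0\neq c\in R$ such that $c\,\cS_{0,1}$ is integral over $R[t]$. Then $c^jP$ is integral over the normal ring $R[z][t]$. So its norm has the form
\[
\operatorname{Nm}(c^jP)=\sum_{|I|=Dj}P_It^I,\qquad P_I\in R[z]_{D(k+j\deg c)},
\]
where $D=[\Frac\cS:\Frac R[t]]$.

Put $E=\Frac R[z]$, and let $w$ be $v_1$ or $v_{-\rho}$. Then $\min_Iw(P_I)$ is the value of the norm under the Gauss extension of $w|_E$ to $E(t)$. It is a sum of $D$ terms $w'(c^jP)$, where each $w'$ is one of the finitely many extensions of that Gauss valuation. Lemma \ref{l-izumi}(2), applied to $\cS[z]\otimes_{R[z]}E$, gives
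\[
\min_Iw(P_I)=Dw(P)+O(j),
\]
with a constant that depends on $\rho$ but not on $P$, $\eps$ or $\theta$. Take for $P'$ a coefficient $P_I$ attaining the minimum for $v_{-\rho}$. Letting $\theta$ and $\eps$ tend to $0$ in \eqref{e-P} proves \eqref{e-sup}.

\emph{Step 3: passing to the vertex.}
Apply Theorem \ref{t-envelope} to the normal projective variety $\Proj R[z]$, with $\cD$ the single point given by $v_1$. It shows that
\[
\Psi(y)=\sup_{k\geq1}\ \sup_{0\neq P\in R[z]_k}\frac1k\Big(\log\big|(P/z^k)(y)\big|+v_1(P)\Big)
\]
is continuous on $\{z\neq0\}^\an$. Let $y_\rho$ be the point given by $v_{-\rho}$. Since $v_{-\rho}(z)=-\rho$, inequality \eqref{e-sup} says that $\Psi(y_\rho)\geq1$. For $f\in R_i$ with $i>0$, we have $|(f/z^i)(y_\rho)|\to0$ as $\rho\to\infty$. So $y_\rho$ converges to the vertex $o$ defined by $R_{>0}$, and $\Psi(o)\geq1$. Finally, $(P/z^k)(o)\in K$ is the coefficient of $z^k$ in $P$. Dividing by it gives the required polynomial.
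\end{proof}

Write $P=\prod_{i=1}^k(z-\alpha_i)$ over an algebraic closure $\bar F$. For \emph{every} extension $\bar v$ of $v$ to $\bar F$, Proposition \ref{p-monic} says that
\begin{equation}\label{e-roots}
\sum_i\big(1-\bar v(\alpha_i-\tsig)\big)_+=k-v_1(P)<\delta k,
\end{equation}
where $a_+=\max(a,0)$.

\begin{proposition}\label{p-lift}
Some $\sigma^{p^e}$ lifts to $H^0(X,p^eL)$.
\end{proposition}
\begin{proof}
Take $\delta=1/8$. Write $\prod_{i,j}(T-\alpha_i+\alpha_j)=\sum_lb_lT^{k^2-l}$, so that $b_l\in R_l$. By Gauss's lemma, every semivaluation $w$ satisfies
\begin{equation}\label{e-diff}
\sum_{i,j}\big(1-w(\alpha_i-\alpha_j)\big)_+=\max_l\,(l-w(b_l)).
\end{equation}
For $w=\bar v$, the left side is less than $k^2/4$ by \eqref{e-roots}. Hence $l-v(b_l)<k^2/4$ for all $l$.

Choose finitely many homogeneous elements $g_a\in R_{>0}$ with $v(g_a)=0$. We require that they generate $R$ and include a scalar multiple of each nonzero $b_l$ with $l>0$. Let $\beta_a$ be a $\deg(g_a)$-th root of $g_a$. Give the $\alpha_i$ and $\beta_a$ degree one, let $\tilde R$ be the normalization of $R[\alpha_i,\beta_a]$, and put $Y=\Proj\tilde R$. The $\beta_a$ generate the ample line bundle $\cO_Y(1)$. By normalizing and blowing up vertical ideals, we find a normal projective model $\cY$ of $Y$ with these properties:
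\begin{itemize}
\item the $\beta_a$ generate a line bundle $\cH$;
\item the sheaves $\cH_i=\cH+\alpha_i\cO_\cY$ and $\varpi\cH^2+(\alpha_i-\alpha_j)^2\cO_\cY$ are invertible;
\item a multiple of $\cO_Y(1)$ has an ample extension.
\end{itemize}
Let $U_i\subset\cY$ be the open set of points at which $(\alpha_i-\alpha_j)^2\in\varpi\cH^2$ for more than $k/2$ indices $j$. It contains $Y$.

The $U_i$ cover $\cY$. Indeed, let $\zeta\in\cY_s$ be the reduction of $y\in Y^\an$, and put $w(f)=-\log\|f(y)\|_{\cH}$. Then $w(g_a)\geq0$, so $w(b_l)\geq v(b_l)$. By \eqref{e-diff}, fewer than $k^2/2$ pairs $(i,j)$ have $w(\alpha_i-\alpha_j)\leq1/2$. So for some $i$ we have $w(\alpha_i-\alpha_j)>1/2$ for more than $k/2$ indices $j$. By the second property of $\cY$, this gives $\zeta\in U_i$.

Two majorities have a common member. So on $U_i\cap U_{i'}$, by normality, $\alpha_i-\alpha_{i'}$ is a section of $\cH$ that vanishes on $(\cY_s)_{\rm red}$. Therefore the sheaves $\cH_i|_{U_i}$ glue to a line bundle $\cM$, and the $\alpha_i$ glue to a section of $\cM$ over $(\cY_s)_{\rm red}$. This section and the $\beta_a$ generate $\cM$ over $(\cY_s)_{\rm red}$. Hence $\cM$ is nef.

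By Fujita vanishing \cite{Kee}, there is an ample extension $\mathcal A$ of some $\cO_Y(a)$ such that $H^1(\cY,\mathcal A\otimes\cM^n)=0$ for all $n\geq0$. We may arrange that $\varpi^c\cM^a\subset\mathcal A\subset\cM^a$ for some $c$. Then $\varpi^c$ kills $H^1(\cY,\cM^q)$ for all $q\geq a$. As in \cite{Keel,Wit}, if $q$ is a large power of $p$, the $\alpha_i^q$ glue modulo $\varpi^{c+1}$. The obstruction to lifting the resulting section modulo $\varpi$ is then divisible by $\varpi^c$, so it vanishes. We obtain $\tau\in\tilde R_q$ with
\[
\tau-\alpha_i^q\in\varpi\cH_i^q\quad\text{on }U_i,\text{ for all }i.
\]

Let $\bar v$ be any extension of $v$, and choose $i$ such that its center lies in $U_i$. Since $\bar v(\beta_a)=0$, a majority of the indices $j$ have $\bar v(\alpha_i-\alpha_j)>0$. By \eqref{e-roots}, a majority have $\bar v(\alpha_j-\tsig)>0$. So $\bar v(\alpha_i-\tsig)>0$, and hence $\bar v(\tau-\tsig^q)>0$.

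As $\bar v$ was arbitrary, the minimal polynomial of $\tau$ over $F$ is $v$-integral and reduces to $(T-\sigma^q)^N$, where $N$ is its degree. Its coefficient of $T^{N-l}$, placed in degree $ql$, is integral over $R$. It therefore lies in $R_{ql}$, because $X_\eta$ is normal. Let $l$ be the largest power of $p$ dividing $N$. Then $\binom Nl$ is prime to $p$, and that coefficient lifts $\pm\binom Nl\sigma^{ql}$.
\end{proof}

Let $R_s=\bigoplus_iH^0(X_s,iL_s)$, and let $R'\subset R_s$ be the image of $\bigoplus_iH^0(X,iL)$. Then $\dim_\Bbbk R'_i=\dim_KR_i$, and $\Frac R'$ is the residue field of $v$ on $\Frac R$.

\begin{proposition}\label{p-ax}
Suppose that $V$ has mixed characteristic, and put $c=p\,v(p)/(p-1)^2$. If $q=p^{e_0}>c$, then $\sigma^q\in\Frac R'$.
\end{proposition}
\begin{proof}
Let $E$ be the completion of $\Frac R$ at $v$. Fix an algebraically closed valued field containing $E$ and $\tsig$, the latter placed in degree one. Ax's lemma \cite[Proposition 1]{Ax} says the following. If $\alpha$ is algebraic over $E$ and $v(\alpha-\alpha')\geq r$ for all its conjugates $\alpha'$, then $v(\alpha-a)\geq r-c$ for some $a\in E$.

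Take $P$ as in Proposition \ref{p-monic}. Some monic irreducible factor $P_1$ of $P$ over $E$ has $v_1(P_1)>(1-\delta)\deg P_1$. As in \eqref{e-roots}, a majority of its roots lie in the disc $v(z-\tsig)\geq1-2\delta$. The Galois group acts transitively on the roots by isometries, and two majorities meet. So all roots $\alpha$ of $P_1$ lie in this disc. By the binomial theorem they satisfy
\[
v(\alpha^q-\tsig^q)\geq\min_{0\leq i\leq e_0}\big(p^i(1-2\delta)+(e_0-i)v(p)\big).
\]
For small $\delta$ the right side exceeds $c$, because $q>c$, $c/p+v(p)\geq c$ and $2v(p)\geq c$. Ax's lemma for $\alpha^q$ now gives $a\in E$ with $v(a-\tsig^q)>0$.
\end{proof}

\section{Volumes in families of pairs}\label{s-volumes}

\begin{proposition}\label{p-volume}
Let $(X,\Delta)\to S$ be a projective family of pairs with lc geometric fibers satisfying \textup{(a)} or \textup{(b)}, and let $A$ be ample. For every $\eps>0$, the divisor $D=K_X+\Delta+\eps A$ has $\vol(D_s)=\vol(D_\eta)$.
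\end{proposition}

The proof is Siu's induction \cite{Siu}, in P\u aun's form \cite{Pau}, with the boundary handled as in \cite{HMX13}. In place of the Ohsawa--Takegoshi theorem we lift traces from alterations, following \cite{BMP,TY}.

Let $\mu\colon Z\to X_s$ be a projective resolution, and let $H$ be very ample on $Z$. We work with actual divisors, and those on $X$ have no vertical components. Fix a rational $d$-form that generates $\omega_{X/S}$ at the generic point of $X_s$. It determines $K_X$ and $K_Z$. For a Weil divisor $N$ on $X$, let $\cF(N)$ be the $\cO_Z$-submodule of the function field of $Z$ generated by the reductions $\bar f$ of all $f\in H^0(X,N)$.

\begin{lemma}\label{l-step}
Let $N$ and $B\geq0$ be Weil divisors on $X$. Let $M$ be a divisor on $Z$ such that $M-dH$ is ample and $\cO_Z(M)\subset\cF(N)$. Let $B_Z$ be a smooth divisor on $Z$, possibly empty or disconnected. Suppose that there are $l\geq1$ and $g\in H^0(X,l(N+B))$ such that $\bar g\neq0$ and $\dv\bar g+lM$ has negative coefficient along each component of $B_Z$. Then
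\[
\cO_Z(K_Z+M+B_Z)\subset\cF(K_X+N+B).
\]
\end{lemma}
\begin{proof}
Let $X'\to X$ be a normal projective birational model on which $H^0(X,N)$ generates an invertible sheaf $\cO_{X'}(N')$. Let $Z_0$ be the strict transform of $X_s$, and let $Z'$ be a normal model dominating $Z$ and $Z_0$. We omit pullbacks from the notation. Since $N'|_{Z'}\geq M$, the free divisor $N'$ is big.

Let $G$ be the positive part of $\dv\bar g+lM$. For small rational $t>0$ put
\[
N'_t=(1-t)N'-\tfrac tl\dv g,\qquad\Xi=(1-\tfrac tl)B_Z+\tfrac tlG,\qquad M'=M+B_Z-\Xi.
\]
Then $N'_t$ is big and semiample, the pushforward of $\lceil N'_t\rceil$ to $X$ is at most $N+B$, and $N'_t|_{Z'}\geq M'$. Also $M'-dH$ is ample. As $G$ contains no component of $B_Z$, the pair $(Z,\Xi)$ is strongly $F$-regular for small $t$, by inversion of adjunction along the smooth divisor $B_Z$ \cite{HaW}.

Put $\mathcal G=\cO_{X'}(-\lceil N'_t\rceil)$. By Theorem \ref{t-plus} there is a finite normal cover $T\to X'$, with $N'_t$ Cartier on $T$, such that the torsion of $H^d(X',\mathcal G)$ dies in $H^d(T,-N'_t)$. Choose a normal projective alteration $Z_1\to Z'$ that maps to $T$ over $X'$ and on which $\Xi$ is Cartier. Each $\lambda\in H^0(Z_1,\omega_{Z_1}(M'))$ has a trace $\Tr\lambda\in H^0(Z,K_Z+M+B_Z)$. We show that these traces lift to $X$ and have no common zero.

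The composition
\[
H^d(X',\mathcal G)\to H^d(T,-N'_t)\to H^d(Z_1,-M')\xrightarrow{\ \lambda\ }\Bbbk
\]
kills torsion, so it lifts to a linear map $H^d(X',\mathcal G)\to V$. For $\pi'\colon X'\to S$ and a finite $V$-module $Q$, Grothendieck duality gives
\[
\operatorname{Hom}_V(H^d(X',\mathcal G),Q)=\operatorname{Hom}(\mathcal G,\mathcal H^{-d}\pi'^!Q),
\]
functorially in $Q$. On the smooth locus of $\pi'$ the last sheaf is $\omega_{X'/S}\otimes Q$. So our lift is a section of $K_{X'/S}+\lceil N'_t\rceil$ whose reduction at the generic point of $Z_0$ is $\Tr\lambda$. It pushes forward to a section of $K_X+N+B$.

Suppose that all the traces vanish at a closed point $z\in Z$. Take $d$ general members of $|H|$ through $z$. Let $\mathcal K$ be their Koszul complex, twisted so that $\mathcal K^{-i}$ is a sum of copies of $\cO_Z((d-i)H)$. Let $\xi\in\mathbf H^0(Z,\mathcal K(-M-B_Z))$ be a nonzero class supported at $z$. The projection $\mathcal K\to\cO_Z[d]$ sends $\xi$ to a class in $H^d(Z,-M-B_Z)$ that is Serre dual to evaluation at $z$. By our assumption and duality on $Z_1$, this class dies in $H^d(Z_1,-M')$.

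Theorem \ref{t-plus} gives $H^i(Z_1^+,(d-i)H-M')=0$ for $i<d$. So $\mathbf H^0(Z_1^+,\mathcal K(-M'))\to H^d(Z_1^+,-M')$ is injective. Hence $\xi$ dies in $\mathbf H^0(Z_2,\mathcal K(-M'))$ for some normal alteration $f\colon Z_2\to Z$ dominating $Z_1$. On the other hand, the trace $f_*\omega_{Z_2}(-\Xi)\to\omega_Z$ is surjective, because $(Z,\Xi)$ is strongly $F$-regular \cite{BST}. By duality, $\cO_Z\to Rf_*\cO_{Z_2}(\Xi)$ splits near $z$. So $\xi$ does not die, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-volume}]
By semicontinuity, it suffices to prove $\vol(D_s)\leq\vol(D_\eta)$. We may assume that $\eps$ is rational and that $A$ is effective and very ample.

In case (a), by continuity of the volume, we may replace $\Delta$ by $(1-\delta)\Delta$ for small rational $\delta>0$. We then blow up strata and take the positive part of the crepant boundary, so that the components of $\Delta$ become disjoint \cite[Proposition 2.36]{KM}. This changes neither volume, and the pullback of $A$ is still free. Put $(Z,\Gamma)=(X_s,\Delta_s)$. Since $V$ is strictly henselian, each component of $\Delta$ has irreducible special fiber.

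In case (b), start from a log resolution of $(X_s,\Delta_s)$ with the positive part of the crepant boundary. Apply the same two operations to this pair, leaving $X$ unchanged, and call the result $(Z,\Gamma)$. The strata we blow up are not contained in the negative part of the crepant boundary. So every component $E$ of $\Gamma$ satisfies
\begin{equation}\label{e-coeff}
0<\operatorname{coeff}_E\Gamma\leq-a(E,X_s,\Delta_s).
\end{equation}

In both cases $\Gamma$ has smooth support and $\lfloor\Gamma\rfloor=0$. It suffices to prove $\vol(D_Z)\leq\vol(D_\eta)$ for $D_Z=K_Z+\Gamma+\eps A$. Let $m$ be sufficiently divisible, and let $0\neq\sigma\in H^0(Z,mD_Z)$. We claim that, for some effective Cartier divisor $N_0$ on $X$,
\begin{equation}\label{e-tower}
\sigma^k\cO_Z\subset\cF(kmD+N_0)\qquad\text{for all }k\geq0.
\end{equation}

Put $\Sigma=\dv\sigma+mD_Z$. In case (a) we may assume that $\Sigma$ and $\Gamma$ have no common component. Indeed, lowering the coefficients of $\Delta$ by those of $\min(\Gamma,\Sigma/m)$ only strengthens \eqref{e-tower}. For $j\geq0$ put
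\begin{align*}
N_j&=jK_X+\lfloor j\Delta\rfloor+\lfloor j\eps\rfloor A+N_0,\\
Q_j&=jK_Z+\lfloor j\Gamma\rfloor+\lfloor j\eps\rfloor A+Q_0,\qquad M_j=Q_j-\lfloor j/m\rfloor\Sigma.
\end{align*}
Choose $Q_0\geq0$ such that $Q_r-dH$ is ample for $0\leq r<m$. Then every $M_j-dH$ is ample. In case (a), take $N_0$ very ample and $Q_0=N_0|_Z$. In case (b), take $N_0$ so large that two conditions hold. First, $\cO_Z(Q_0)\subset\cF(N_0)$. Second, for $0\leq r<m$ there is $g_r\in H^0(X,N_r-A)$ with $\bar g_r\neq0$ and $\dv\bar g_r+Q_r$ negative along every component of $\Gamma$. Both can be arranged by lifting finitely many rational functions from $Z$ to $X$.

We prove $\cO_Z(M_j)\subset\cF(N_j)$ by induction on $j$. For $j=km$ this gives \eqref{e-tower}. We want to apply Lemma \ref{l-step} to $N_j$ and $M_j$, with
\[
B=\lfloor(j+1)\Delta\rfloor-\lfloor j\Delta\rfloor,\qquad B_Z=\lfloor(j+1)\Gamma\rfloor-\lfloor j\Gamma\rfloor.
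\]
Since $A$ is free and $\Sigma\geq0$, the lemma implies the statement for $j+1$. It remains to find $g$. If $B_Z=0$, any section of $N_j$ with nonzero reduction will do, so assume $B_Z\neq0$.

In case (b), write $j=km+r$ with $0\leq r<m$. By Lemma \ref{l-adj} and \eqref{e-coeff}, some $g'\in H^0(X,l(kmD+A))$ vanishes on none of the centers $\mu(E)$, for $E$ a component of $\Gamma$. By \eqref{e-coeff} again, $\dv\bar g'+lkmD_Z$ has coefficient at most $0$ along each $E$. Take $g=g'g_r^l$.

In case (a), let $X'\to X$ be the normalized blow-up of the base ideal of $N_j$, with free part $N'$. By induction $\cO_Z(M_j)\subset\cF(N_j)\subset\cO_Z(Q_j)$. So $X'\to X$ is an isomorphism near $X_s\setminus\Sigma$. On the normalized strict transform of $X_s$, the divisor $N'-M_j$ is effective and supported over $\Sigma$. As $M_j$ is ample, no curve of $X'_s$ meeting $X_s\setminus\Sigma$ is $N'$-trivial. Thus the contraction defined by $N'$ is an isomorphism near $X_s\setminus\Sigma$, and $lN'+B$ is globally generated there for $l\gg0$. Take for $g$ a section that generates it at the generic points of $B_Z$. Then $\dv\bar g+lM_j$ has coefficient $-1$ along $B_Z$. This proves \eqref{e-tower}.

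Finally, assume that $D_Z$ is big, as otherwise there is nothing to prove. Choose one $N_0$ such that \eqref{e-tower} holds for a basis of $H^0(Z,mD_Z)$. Let $M$ be the free part of a resolution of $|mD_Z|$. Let $N'$ be the free part of $|kmD+N_0|$ on a model $X'$, and let $Z_0\subset X'$ be the strict transform of $X_s$. On a common model we have $N'|_{Z_0}\geq kM$, and both sides are nef. Hence
\[
\vol(kmD_\eta+N_{0,\eta})\geq(N'^{\,d}\cdot X'_s)\geq(N'^{\,d}\cdot Z_0)\geq k^d(M^d).
\]
Letting $k\to\infty$ gives $\vol(D_\eta)\geq(M^d)/m^d$. We conclude by (F3).
\end{proof}

\section{Proofs}\label{s-proofs}

\begin{lemma}\label{l-rings}
Let $X\to S$ be a projective family and $L$ a Cartier divisor, with $R'\subset R_s$ as in Section \ref{s-criterion}. Suppose that $R'_1\neq0$ and that each element of $R_s$ has a $p^e$-th power in $R'$ for some $e$. Then $\dim R_{s,m}/\dim R'_m$ converges to $[\Frac R_s:\Frac R']$, which is a power of $p$. If $q$ is a power of $p$ with $R_s^{\,q}\subset\Frac R'$, then $\{\sigma\in R_{s,m}:\sigma^q\in R'\}$ has dimension $(1-o(1))\dim R_{s,m}$.
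\end{lemma}
\begin{proof}
The extension of fraction fields is finitely generated and purely inseparable. We can exhaust $R'\subset R_s$ by finite extensions $B'\subset B$ of finitely generated graded algebras with the same two fraction fields, with $B'_1\neq0$. For each of these, $\dim B_m/\dim B'_m$ tends to the degree of the extension. So the first assertion follows from (F2).

The ring $B'[B^q]$ is finite and birational over $B'$. Its conductor therefore contains a homogeneous element $c\neq0$, and $(cB)^q\subset R'$. The second assertion follows from (F2) as $B$ grows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-criterion}]
The hypotheses pass to multiples of $L$. So Proposition \ref{p-lift} gives the lifting, under either hypothesis on volumes.

Conversely, suppose that $L_\eta$ is big and that the lifting holds. Replace $L$ by a multiple with $R'_1\neq0$. Each $v$-unit of $F$ is a quotient of two sections of the same degree, both of valuation zero. So $\Frac R'=\Frac R_s$, and Lemma \ref{l-rings} gives $\vol(L_s)=\vol(L_\eta)$.
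\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $L$ be the least positive Cartier multiple of $K_X+\Delta$. It satisfies \eqref{e-vol} by Proposition \ref{p-volume}. If $L_\eta$ is not pseudoeffective, then neither is $L_s$, and there are no nonzero sections to lift. Otherwise Theorem \ref{t-criterion} applies. Since Frobenius is additive, an exponent that works for a basis of $R_{s,m}$ works for all of $R_{s,m}$. The rings $R'$ and $R_s$ have the same transcendence degree, and $R'$ has the Hilbert function of $R$. By (F2), the Kodaira dimensions agree.

If $R_s$ is finitely generated, an exponent that works for its generators works in every degree. Moreover $R_s$ is then finite over $R'$, so $R'$ is finitely generated by the Artin--Tate lemma. By Nakayama's lemma in each degree, $\bigoplus_iH^0(X,iL)$ is finitely generated over $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-mixed}]
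If its log canonical divisor is pseudoeffective, the geometric generic fiber has a good minimal model by \cite{OAI}, \cite[Theorem 1.1]{HJL} and the Lefschetz principle. Apply Theorem \ref{t-main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-effective}]
Let $L$ be a Cartier multiple of $K_X+\Delta$ with $R'_1\neq0$. Parts (1) and (2) follow from Theorem \ref{t-main} and Lemma \ref{l-rings}, with $q=[\Frac R_s:\Frac R']$. For (3), Proposition \ref{p-ax} applied to the multiples of $L$ shows that we may take $q=p^{e_0}$. If $v(p)\leq p-2$, then $p\,v(p)<(p-1)^2$, so $e_0=0$ is allowed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-threefolds}]
The special fiber has a projective log resolution by \cite{CP}. Each geometric fiber with pseudoeffective log canonical divisor has a good minimal model. In characteristic $p>42$ this follows from \cite[Theorem 1.1]{HNT} and \cite[Theorem 1.1]{BWX}, and in characteristic zero from the threefold MMP and \cite{KMM}. In particular the log canonical ring of $(X_s,\Delta_s)$ is finitely generated. Apply Theorem \ref{t-main}.
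\end{proof}

\section{An example}\label{s-example}

We test Theorem \ref{t-effective} on ruled surfaces built from a $p$-power torsion line bundle with trivial reduction, an idea taken from \cite{Bri20}. Let $q=p^j$ with $j\geq1$, and let $V=W(\overline{\mathbf F}_p)[\zeta_q]$, so that $v(p)=p^{j-1}(p-1)$. Let $E\to S$ be an elliptic curve with ordinary reduction. Its formal group is $\widehat{\mathbf G}_m$, so $E$ carries a line bundle $M$ of order $q$ with $M_s$ trivial.

Let $X=\bP(\cO_E\oplus M)$, with its two disjoint sections $C_0$ and $C_\infty$. Then $K_X\sim-C_0-C_\infty$, the divisors $qC_0$ and $qC_\infty$ span a free pencil, and $X_s=E_s\times\bP^1$. Take general members $G_1,\dots,G_5$ of the pencil and put $\Delta=\frac1{2q}\sum G_i$. Then $\Delta_s$ is one half of the sum of five distinct fibers of $X_s\to\bP^1$, and both fibers of $(X,\Delta)$ are klt. The divisor $K_X+\Delta\sim_\bQ\frac12C_0$ is semiample, so (b) holds.

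Let $n$ be divisible by $q$. The space $H^0(X_s,nC_0)$ consists of the binary forms of degree $n$. Since $H^0(X,nC_0)\cong\bigoplus_{i=0}^nH^0(E,M^i)$, the forms that lift are exactly the $q$-th powers. So $P_m(X_s)/P_m(X_\eta)\to q$, and Theorem \ref{t-effective}(2) fails for every $e_0<j$. For odd $p$, the least exponent allowed by Theorem \ref{t-effective}(3) is $e_0=j$, so that bound is attained. Taking $j=1$ shows that, for every $p$, the ratio can tend to $p$ when $v(p)=p-1$.

\end{document}
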